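\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title[Collapse and Run--Up of a Bore]{On the Collapse and Run--Up of a Bore on a Sloping Beach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a shock that runs into the vacuum boundary of a fluid at rest under gravity, for the shallow water equations and, more generally, the isentropic Euler equations with $1<\gamma<3$. For arbitrary shock strength, a general beach and large $C^1$ data, we prove that the shock reaches the boundary with a finite positive speed unless a second wave breaks first. Such breaking is excluded under explicit conditions, and for uniform bores on a plane beach. In these cases the flow has a unique entropy continuation past the collision, in which the shoreline falls freely. We also prove the onset of the backwash bore. This establishes, in the piecewise $C^1$ class, the picture predicted by Keller, Levine and Whitham, Ho and Meyer, and Shen and Meyer in 1960--1963.
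\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setting of the problem}
Consider the one--dimensional isentropic Euler equations in a potential $b$,
\begin{equation}\label{euler}
\left\{\begin{aligned}
&\rho_t+(\rho u)_x=0,\\
&(\rho u)_t+(\rho u^2+p)_x=-\rho\, b'(x),
\end{aligned}\right.
\qquad p=\frac{\rho^\gamma}{\gamma},\quad 1<\gamma<3.
\end{equation}
For $\gamma=2$ these are the shallow water equations, with depth $\rho$, velocity $u$ and bottom elevation $b$. We put $\theta=(\gamma-1)/2$. The sound speed, the characteristic speeds and the Riemann invariants are
\[
c=\rho^\theta,\qquad \lambda_\pm=u\pm c,\qquad r=u+\frac c\theta,\qquad s=u-\frac c\theta .
\]
The curves $dx/dt=\lambda_\pm$ are called $C_\pm$ characteristics. Fix $x_0<0$ and assume that
\[
b\in C^2(\mathbb R),\quad b',b''\text{ are bounded},\quad b(0)=0,\quad b'>0\text{ on }[x_0,0].
\]
We write $\beta=b'(0)$ and $B=\sup|b''|$. In $x>x_0$ the fluid is initially in the state of rest
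\begin{equation}\label{rest}
u=0,\qquad \bar c^{\,2}=\bar\rho^{\,\gamma-1}=-(\gamma-1)b(x)\ \text{ for }x\le0,\qquad \bar\rho=0\ \text{ for }x>0 .
\end{equation}
The shoreline $x=0$ is a physical vacuum boundary, that is, $\bar c^{\,2}$ is comparable to the distance from it. In $x\le x_0$ the initial data satisfy
\begin{equation}\label{data}
r_0,s_0\in C^1((-\infty,x_0]),\qquad \rho_0>0,\qquad r_0'(x),\,s_0'(x)\to0\ \text{ as }x\to-\infty ,
\end{equation}
and the two states at $x_0$ satisfy the shock conditions \eqref{RH} below. These assumptions are in force throughout.

We impose no compatibility of first order at $(0,x_0)$, so $s_x$ may jump across the $C_-$ characteristic $\Gamma$ issuing from that point. By \emph{piecewise $C^1$} we mean continuous, and $C^1$ up to the boundary on each side of $\Gamma$. The derivative $r_x$ does not jump, since $\Gamma$ is not characteristic for $r$.

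\begin{definition}
A {\rm bore solution} on $[0,T)$ consists of a $C^1$ curve $x=X(t)<0$ with $X(0)=x_0$, the state \eqref{rest} in $x>X(t)$, and a piecewise $C^1$ solution with $\rho>0$ in $x\le X(t)$. We require that $r_x,s_x$ be bounded in $x\le X(t)$ on compact time intervals, and that, with $V=X'$,
\begin{equation}\label{RH}
\rho\,(V-u)=\bar\rho\,V,\qquad p-\bar p=\bar\rho\,Vu,\qquad \rho>\bar\rho,\qquad V>0\qquad\text{on }x=X(t).
\end{equation}
\end{definition}

The problem is to determine whether and how the bore reaches the shoreline, and what happens afterwards. Keller, Levine and Whitham \cite{KLW} studied a uniform incident bore numerically and by Whitham's approximate rule \cite{Wh}. They found that its height collapses to zero while its speed tends to a finite value $U$. Ho and Meyer \cite{HM} derived the asymptotics of the collapse, taking the existence of the solution for granted and imposing a monotonicity hypothesis on the incoming wave; see also \cite{SM2,BW}. From an asymptotic solution, Shen and Meyer \cite{SM3} predicted that the shoreline then moves like a particle thrown up the beach with speed $U$. They also conjectured that a new bore, facing the land, forms in the backwash. Hibberd and Peregrine \cite{HP} observed this bore numerically. Several special solutions are known. Antuono \cite{An} found the bore on a plane beach for which the incoming Riemann invariant is constant, and particular run--up flows with secondary bores are computed in \cite{PGB,AH}.

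The rigorous theory of vacuum boundaries has a different scope. Local well--posedness at a physical vacuum was proved by Jang and Masmoudi \cite{JM} and Coutand and Shkoller \cite{CS}, and for the shoreline problem by Lannes and M\'etivier \cite{LM}. Gradient blowup at a vacuum boundary was recently obtained by Jang, Liu and Masmoudi \cite{JLM}. These works concern flows without shocks. Compensated compactness \cite{LPS} gives entropy solutions with shocks and vacuum, but neither their structure nor their uniqueness, and Glimm's interaction estimates break down near the vacuum \cite{LS}. Apart from special solutions, we know of no existence theorem that follows a bore to the shoreline and through the collision.

\subsection{Main results}
The flow behind the bore is measured by
\begin{equation}\label{n}
n(t)=\sup_x\,\max\{|r_x|,\,-s_x\},\qquad N_0=n(0).
\end{equation}
After the bore has disappeared, the supremum is taken over the whole fluid. Notice that $n$ gives no upper bound for $s_x$. Let $N(t;K)$ solve $N'=N^2+B$, $N(0)=K\ge0$. Its lifespan is
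\[
\cT(K)=\int_K^\infty\frac{dy}{y^2+B}\in(0,\infty].
\]
Finally, $J=r-\bar c/\theta$ denotes the jump of $r$ at the bore, and $J_0$ is its initial value.

\begin{theorem}[Collapse of the bore]\label{t1}
There is a unique maximal bore solution, and its lifespan satisfies $T<\int_{x_0}^0dx/\bar c<\infty$. Exactly one of the following holds.
\begin{enumerate}
\item[(a)] $X(T-)<0$, and $\min\{r_x,s_x\}$ is unbounded from below as $t\uparrow T$.
\item[(b)] $X(T-)=0$, and there is $U\in(0,\infty)$ such that, on the bore and as $t\uparrow T$,
\begin{equation}\label{law}
V\to U,\qquad u\to U,\qquad \rho^\gamma\sim\gamma U^2\bar\rho,\qquad c^{2\gamma}\sim\Lambda\,(T-t),
\end{equation}
where $\Lambda=(\gamma-1)\gamma^{\gamma-1}\beta\,U^{2\gamma-1}$.
\end{enumerate}
Case {\rm(b)} occurs, with $n$ bounded on $[0,T)$, whenever
\begin{equation}\label{crit}
\int_{x_0}^0\frac{dx}{\bar c}\le\cT(N_0)\qquad\text{or}\qquad 2|x_0|\sqrt{N_0^2+B}\le\frac{\gamma-1}{\gamma+1}J_0 .
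\end{equation}
\end{theorem}

We call the collapse \emph{regular} if (b) holds and $n$ is bounded on $[0,T)$. For given $b$ and $N_0$, condition \eqref{crit} covers bores of every strength that start near the shore, and strong bores that start at any distance.

By an \emph{entropy solution} we mean a measurable pair $(\rho,u)$ with $\rho\geq 0$ and $|u|+c\le C(1+|x|)$ locally in time that satisfies \eqref{euler} and
\begin{equation}\label{energy}
\eta_t+\big((\eta+p)u\big)_x\le-\rho u\,b',\qquad \eta=\tfrac12\rho u^2+\frac{p}{\gamma-1},
\end{equation}
weakly, with the initial values included in the weak formulations.

\begin{theorem}[Run--up]\label{t2}
Assume that the collapse is regular, and let
\begin{equation}\label{Y}
Y''=-b'(Y),\qquad Y(T)=0,\qquad Y'(T)=U .
\end{equation}
The solution extends to an interval $[0,T_1)$, $T<T_1\le\infty$, with the following properties.
\begin{enumerate}
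\item[(i)] For $t\ge T$ the fluid occupies exactly $x<Y(t)$. The solution is piecewise $C^1$ there, and is continuous up to $x=Y(t)$, where $\rho=0$ and $u=Y'$. The function $n$ is locally bounded on $[0,T_1)$, and $T_1\ge t+\cT(n(t))$ for all $t<T_1$.
\item[(ii)] As $(t,x)\to(T,0)$ with $t\ge T$ and $x<Y(t)$,
\begin{equation}\label{profile}
Y(t)-x\sim\frac{\gamma+1}{\gamma-1}(t-T)\,c+\kappa\,c^{2\gamma+1},\qquad
\kappa=\frac1\Lambda\Big(1+\frac{1}{\theta(2\gamma+1)}\Big).
\end{equation}
For each fixed $t\in(T,T_1)$ the ratio $c/(Y(t)-x)$ stays between positive constants as $x\uparrow Y(t)$. If $B=0$, it tends to $\frac{\gamma-1}{(\gamma+1)(t-T)}$.
\item[(iii)] On $[T,T_1)$ it is the only entropy solution with the same density and momentum at time $T$.
\end{enumerate}
\end{theorem}

Condition \eqref{crit} does not cover a weak bore followed by level water, which is the classical test case. To treat it, let $\gamma=2$, $b(x)=x$, $d=|x_0|$ and $m_0>1$. The state behind a bore of depth ratio $m_0$ at $x_0$ is
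\[
\rho_1=m_0d,\qquad u_1=(m_0-1)\sqrt{d(m_0+1)/(2m_0)} .
\]
We consider two problems.
\begin{enumerate}
\item[(I)] The data in $x\le x_0$ are $u_0=u_1$ and $\rho_0=\rho_1+x_0-x$.
\item[(II)] The flow is sought in $x_0\le x\le X(t)$, with $u+2c=u_1+2\sqrt{\rho_1}$ on $x=x_0$. Here we assume that the inflow is subcritical, $u_1<\sqrt{\rho_1}$.
\end{enumerate}
Problem (II) is the usual model of a uniform bore that arrives from a flat bed at the toe $x_0$ of the beach; compare \cite{KLW,HP}.

\begin{theorem}[Uniform bores]\label{t3}
In Problem {\rm(I)} for every $m_0>1$, and in Problem {\rm(II)} for every subcritical $m_0>1$, the bore reaches the shoreline and $n$ stays bounded. The law \eqref{law} holds, and near $(T,0)$ the flow continues with the shoreline \eqref{Y} and the profile \eqref{profile}. There is an absolute constant $C$ such that
\begin{equation}\label{weak}
C^{-1}\sqrt d\,(m_0-1)^{2/5}\le U\le C\sqrt d\,(m_0-1)^{2/5}\qquad\text{for }1<m_0\le2 .
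\end{equation}
\end{theorem}

The last result concerns the conjecture of Shen and Meyer. It holds for all $1<\gamma<3$.

\begin{theorem}[Onset of the backwash bore]\label{t4}
Let $b(x)=x$ and $r_0'<0\le s_0'$, and assume that the collapse is regular. Then $T_1<\infty$. There is a $C_+$ characteristic along which, as $t\uparrow T_1$, the density stays bounded away from zero, $s_x$ stays bounded, and $r_x,\rho_x\to-\infty$.

If $N_0\sup r_0<1$, then the collapse is automatically regular, the shoreline attains its maximum $U^2/2$ before $T_1$, and $u<0$ in the whole fluid for $t$ close to $T_1$.
\end{theorem}

\begin{remark}
For shallow water, \eqref{law} is the law $\rho\sim U\sqrt{2\bar\rho}$ of \cite{KLW,HM}, and \eqref{profile} reads
\[
Y(t)-x\sim3(t-T)\rho^{1/2}+\frac{7}{10\,\beta U^3}\,\rho^{5/2}.
\]
The first term is the thin sheet of \cite{SM3}. The second gives $\rho\sim C|x|^{2/5}$ at the instant of collapse. For every $\gamma$, the collision changes the boundary behavior from $c^2\asymp\mathrm{dist}$ to $c\asymp\mathrm{dist}$.
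\end{remark}

\begin{remark}
Part {\rm(b)} of Theorem \ref{t1} uses no monotonicity, no smallness, and no uniform bound on derivatives as $t\uparrow T$. In particular, no $C^1$ wave from behind can make the bore arrive with zero speed.
\end{remark}

\begin{remark}
The theorems follow the flow until the next wave breaks. We do not continue it past case {\rm(a)} or past $T_1$. Thus Theorem \ref{t4} gives the gradient catastrophe that starts the backwash bore, and not its later motion. Before time $T$, uniqueness is asserted among bore solutions.
\end{remark}

\subsection{A sketch of the proofs}
At the collision the two characteristic speeds and the shock speed coincide, the compression ratio is infinite, and $s_x$ is unbounded. Hence the local theory gives no lower bound on the lifespan near that point.

We regard the Rankine--Hugoniot conditions as a dissipative boundary condition for the waves behind the shock. This is a known way of obtaining $C^1$ estimates; see Li \cite{Li} and, for strong shocks in nozzles, Qu, Wang, Yu and Zhang \cite{QWYZ}. Here it has to be uniform up to the vacuum. Identity \eqref{reflect} shows that the reflection coefficient for derivatives is less than one, and that the singular forcing caused by the decreasing depth has a favorable sign. As a result $n$ obeys a Riccati inequality that involves neither the depth nor the shock strength.

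A second identity shows that $J$ increases near the shore, and this gives $U>0$. The run--up region is then swept out by the $C_-$ characteristics that the bore emits before it disappears, and the shoreline is their limit. For uniform bores we add a positivity argument, based on an integrated form of the hodograph equations of Carrier and Greenspan \cite{CG}.

Section \ref{s2} collects preliminaries, and Section \ref{s3} treats the shock boundary. Theorems \ref{t1}--\ref{t4} are proved in Sections \ref{s4}--\ref{s7}, in that order.

\section{Preliminaries}\label{s2}
\subsection{Equations along characteristics}
Set $\partial_\pm=\partial_t+\lambda_\pm\partial_x$ and
\[
\mu=\frac{\gamma+1}4,\qquad \nu=\frac{3-\gamma}4>0,\qquad\text{so that}\qquad \mu+\nu=1,\quad \mu-\nu=\theta .
\]
Then $\lambda_+=\mu r+\nu s$ and $\lambda_-=\nu r+\mu s$. For $\rho>0$, system \eqref{euler} is equivalent to
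\begin{equation}\label{diag}
\partial_+r=-b',\qquad \partial_-s=-b',
\end{equation}
and it implies
\begin{gather}
\partial_+\rho=-\rho s_x,\qquad \partial_-\rho=-\rho r_x,\label{rho}\\
\partial_+r_x=-\mu r_x^2-\nu r_xs_x-b'',\qquad \partial_-s_x=-\mu s_x^2-\nu r_xs_x-b''.\label{ric}
\end{gather}
Equations \eqref{ric} are valid for piecewise $C^1$ solutions. Indeed, if $x(t,\xi)$ is the $C_+$ characteristic from $(0,\xi)$, one differentiates $r(t,x(t,\xi))=r_0(\xi)-\int_0^tb'$ in $\xi$ and uses $\partial_tx_\xi=(\lambda_+)_xx_\xi$. The argument for $s$ is the same. Following Lax \cite{Lax}, put $q=\rho^{-\nu}r_x$. Then
\begin{equation}\label{lax}
\partial_+q=-\mu\rho^\nu q^2-\rho^{-\nu}b'',\qquad \partial_-\rho^{-\nu}=\nu q .
\end{equation}
The function $\rho^{-\nu}s_x$ satisfies the first of these equations with $\partial_-$ in place of $\partial_+$.

\subsection{Local solutions}
We use the classical local theory of Li and Yu \cite{LY} in the following form.

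\begin{lemma}[\cite{LY}]\label{local}
For \eqref{diag} with $\rho>0$, each of the following problems has a unique local solution.
\begin{enumerate}
\item[(1)] The Cauchy problem with $C^1$ data that are constant near $\pm\infty$. The solution is $C^1$. If $s$ has a corner initially, the corner travels along a $C_-$ characteristic.
\item[(2)] The problem in an angle, with boundary values that agree at the vertex. The right side is a free boundary on which $X'=\mathcal V(X,r)$ and $s=\mathcal S(X,r)$, where $\mathcal V,\mathcal S\in C^2$ and $\lambda_-<X'<\lambda_+$. The left side is a $C_-$ characteristic, or a vertical line on which $\lambda_-<0<\lambda_+$, and it carries given $C^1$ values of $r$. The solution is $C^1$ in the angle.
\end{enumerate}
The solutions can be continued as long as their first derivatives stay bounded and the strict inequalities above hold uniformly.
\end{lemma}

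The solvability condition of \cite{LY} in an angle asks that the product of the two reflection coefficients be less than one in modulus. It holds here because the left side does not reflect.

\subsection{A one--sided lifespan estimate}
\begin{lemma}\label{half}
At time $t_0$, let data with $\rho>0$ and bounded derivatives be given on $(-\infty,x_1]$. Assume that they are $C^1$, except possibly for one corner of $s$, and that $n(t_0)\le K$. Then there is a unique solution for $t_0\le t<t_0+\cT(K)$ to the left of the $C_-$ characteristic from $(t_0,x_1)$. It has $\rho>0$, the derivatives $r_x,s_x$ are bounded on compact time intervals, and $n(t)\le N(t-t_0;K)$.
\end{lemma}

\begin{proof}
Modify the data outside an interval $[a,x_1]$ so that they are constant near $\pm\infty$ and obey the same bounds. Then apply Lemma \ref{local}. Since $\nu>0$ and $\mu+\nu=1$, \eqref{ric} gives
\begin{equation}\label{onesided}
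\partial_+|r_x|\le n^2+B,\qquad \partial_-\max\{-s_x,0\}\le n^2+B .
\end{equation}
Hence $n(t)\le K+\int_{t_0}^t(n^2+B)$, and so $n(t)\le N(t-t_0;K)$. Where $s_x>0$ we have $\partial_-s_x\le\nu n s_x+B$, so $s_x$ is bounded as long as $n$ is. By \eqref{rho}, $\rho$ stays positive. Thus the solution exists up to $t_0+\cT(K)$.

The bounds on $r_x,s_x$ do not depend on $a$. Therefore the $C_+$ characteristic from $a$ tends to $-\infty$ with $a$, locally uniformly in time. Finite speed of propagation completes the proof.
\end{proof}

\section{Dissipation at the Shock Boundary}\label{s3}
In this section all quantities are evaluated on the bore, and a dot denotes the time derivative along it.

\subsection{Shock relations}
Define the compression ratio and the two Mach numbers by
\[
m=\frac{\rho}{\bar\rho}>1,\qquad \bar M=\frac V{\bar c},\qquad M=\frac{V-u}{c}.
\]
Conditions \eqref{RH} are equivalent to
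\begin{equation}\label{mach}
u=\Big(1-\frac1m\Big)V,\qquad \bar M^2=\frac{m(m^\gamma-1)}{\gamma(m-1)},\qquad \bar M>0,
\end{equation}
and they give $M=\bar M m^{-2\mu}$.

\begin{lemma}\label{ineq}
We have $m^\mu<\bar M$ and $1/\bar M<M<m^{-1/2}$. Moreover,
\begin{equation}\label{three}
m^\mu(1-M)<\bar M-1,\qquad 0<c(1-M)<J<\frac{\gamma+1}{\gamma-1}V,\qquad 0<u<V<r .
\end{equation}
\end{lemma}

\begin{proof}
With $m=e^{2y}$,
\[
m^\theta<m^\theta\,\frac{\sinh\gamma y}{\gamma\sinh y}=\frac{m^\gamma-1}{\gamma(m-1)}<m^{\gamma-1}.
\]
Thus $m^{2\mu}<\bar M^2<m^\gamma$, which gives the first assertions. It follows that $m^\mu(1-M)<\bar M(1-1/\bar M)$. Next, $c(1-M)=u+c-V<u+c-\bar c<J$, because $\theta<1$. Since $V>m^\mu\bar c>c$ and $V>u$, we get $J<r<(1+1/\theta)V$. Finally, $V=u+Mc<r$.
\end{proof}

In particular $\lambda_-<V<\lambda_+$ and $V>\bar c$, so the bore is a Lax shock. For fixed $X<0$, both $u$ and $c$ have positive derivatives with respect to $m$. Hence $V$ and $s$ are $C^2$ functions of $(X,r)$. Lemmas \ref{local} and \ref{half} now give a unique maximal bore solution. It can be continued past a time $T$ if $r_x,s_x$ are bounded on $[0,T)$, $X(T-)<0$, and $\inf m>1$.

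\subsection{The reflection identity}
\begin{lemma}\label{identities}
Along the bore,
\begin{align}
\dot r&=-b'-c(1-M)r_x,\qquad \dot J=(\bar M-1)b'-c(1-M)r_x,\label{Jdot}\\
\frac{(1+M)^2}{M}\,\dot u&=\Big(M+\frac1M\Big)\dot r+(\bar M^2+1)b',\label{udot}\\
s_x&=-\Big(\frac{1-M}{1+M}\Big)^3r_x+\frac{2M(\bar M^2+3)}{(1+M)^3}\,\frac{b'}{c}.\label{reflect}
\end{align}
\end{lemma}

\begin{proof}
Put $\sigma=c/\theta$ and $\bar\sigma=\bar c/\theta$. By \eqref{rest}, $\dot{\bar\sigma}=-\bar Mb'$. Together with \eqref{diag}, this gives \eqref{Jdot} and $\dot s=-b'+c(1+M)s_x$.

The mass flux is $j=\rho cM=\bar\rho\,\bar c\,\bar M$, and \eqref{RH} says that $p-\bar p=ju$ and $1/\bar\rho-1/\rho=u/j$. Differentiate $u^2=(p-\bar p)(1/\bar\rho-1/\rho)$ and use $dp=\rho c\,d\sigma$ and $d(1/\rho)=-d\sigma/(\rho c)$. The result is
\[
2\dot u=\Big(M+\frac1M\Big)\dot\sigma-\Big(\bar M+\frac1{\bar M}\Big)\dot{\bar\sigma}
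=\Big(M+\frac1M\Big)\dot\sigma+(\bar M^2+1)b' .
\]
Substituting $\sigma=r-u$ gives \eqref{udot}. Substituting $2u=r+s$ and $2\sigma=r-s$ gives
\[
(1+M)^2\dot s=(1-M)^2\dot r+2M(\bar M^2+1)b' .
\]
The expressions for $\dot r$ and $\dot s$ turn this into \eqref{reflect}.
\end{proof}

\begin{proposition}\label{max}
For a bore solution, $n(t)\le N(t-t_0;n(t_0))$ whenever $0\le t_0\le t<T$ and $t-t_0<\cT(n(t_0))$. Moreover,
\begin{equation}\label{Jlow}
J(t)\ge J_0\exp\Big(-\int_0^tn\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\tilde n(t)=n(t_0)+\int_{t_0}^t(n^2+B)$. Backward $C_+$ characteristics reach the line $t=t_0$, so \eqref{onesided} gives $|r_x|\le\tilde n$. A backward $C_-$ characteristic reaches either that line or the bore. On the bore, \eqref{reflect} gives $-s_x\le|r_x|\le\tilde n$. By \eqref{onesided} again, $-s_x\le\tilde n$ everywhere. Thus $n\le\tilde n$ and $\tilde n'\le\tilde n^2+B$, which proves the first claim. By \eqref{Jdot} and \eqref{three}, $\dot J\ge-nJ$.
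\end{proof}

\section{Collapse of the Bore}\label{s4}
In this section we prove Theorem \ref{t1}.

\subsection{The alternative}\label{alt}
Since $V>\bar c(X)$, we have $T<\int_{x_0}^0dx/\bar c$. The integral is finite because $\beta>0$.

On the $C_+$ characteristic from $\xi$ we have $\lambda_+\le r\le r_0(\xi)+T\sup|b'|$, and $r_0(\xi)=o(|\xi|)$ by \eqref{data}. So we can fix $\xi_1$ such that $x(t,\xi_1)<x_0$ for all $t<T$. Let $\mathcal R$ be the region between this curve and the bore. Backward characteristics of both families stay in $\mathcal R$ until they meet $\{0\}\times[\xi_1,x_0]$ or, in the case of $C_-$, the bore. In particular $r$ is bounded in $\mathcal R$. By \eqref{three}, $u$ and $V$ are bounded on the bore.

Suppose that $X(T-)<0$ and $r_x,s_x\ge-K$. Where $r_x>0$ we have $\partial_+r_x\le\nu Kr_x+B$. So $r_x$, and hence $n$, is bounded. By \eqref{Jlow}, $\inf J>0$, and therefore $\inf m>1$. On the bore, $\bar c$ is bounded away from zero and $\bar M$ is bounded. Thus \eqref{reflect} bounds $s_x$ there, and \eqref{ric} bounds it everywhere. The solution can then be continued past $T$, a contradiction. This proves that $X(T-)<0$ implies (a).

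\subsection{The terminal speed}
Assume now that $X(T-)=0$.

\smallskip
\noindent\textbf{Step 1. Existence of the limit.}
Let $\xi(t)$ be the label of the $C_+$ characteristic that meets the bore at time $t$. It decreases to some $\xi_*\ge\xi_1$, and
\[
r(t,X(t))=r_0(\xi(t))-\int_0^tb'\big(x(t',\xi(t))\big)\,dt' .
\]
By dominated convergence, this has a finite limit $U$. Since $\bar c(X(t))\to0$, also $J\to U$.

\smallskip
\noindent\textbf{Step 2. Positivity of the limit.}
Let $Q(t)$ and $Z(t)$ be the suprema of $\max\{q,0\}$ and $\rho^{-\nu}$ over the part of $\mathcal R$ up to time $t$. On the bore $\rho^{-\nu}<\bar\rho(X(t))^{-\nu}$, and the right side increases with $t$. Integrating \eqref{lax} along the two families, we find
\[
(Q+Z)(t)\le C\bar\rho(X(t))^{-\nu}+C\int_0^t(Q+Z).
\]
Gronwall's inequality gives $Q(t)\le C\bar\rho(X(t))^{-\nu}$. Hence $r_x\le Cm^\nu$ on the bore. Since $c=\bar c\,m^\theta$, \eqref{Jdot} and \eqref{three} yield
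\[
\dot J\ge(\bar M-1)b'-C\bar c\,m^\mu(1-M)\ge(\bar M-1)(b'-C\bar c).
\]
The right side is positive for $t$ near $T$. As $J>0$, we conclude that $U>0$.

\smallskip
\noindent\textbf{Step 3. The collapse law.}
By \eqref{RH}, $\rho^\gamma=\bar\rho^{\,\gamma}+\gamma\bar\rho Vu\to0$. Therefore $c\to0$, $u=r-c/\theta\to U$ and $V=u+Mc\to U$. The same identity now gives $\rho^\gamma\sim\gamma U^2\bar\rho$. Raising it to the power $\gamma-1$ and using $\bar\rho^{\,\gamma-1}\sim(\gamma-1)\beta U(T-t)$, we obtain \eqref{law}.

\subsection{Sufficient conditions}
It is enough to show that \eqref{crit} implies $T<\cT(N_0)$. Then $n$ is bounded by Proposition \ref{max}, and (a) is excluded. For the first condition this is immediate.

For the second, suppose that $T\ge\cT(N_0)$. Then $N_0^2+B>0$. Put $P(t)=N(t;N_0)^2+B$, so that $P'=2NP$. By \eqref{Jlow}, $J\ge J_0(P(0)/P)^{1/2}$. Also $-(1/P)'=2N/P\le2P^{-1/2}$, and $P\to\infty$ as $t\uparrow\cT(N_0)$. Using \eqref{three}, we get
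\[
\frac{\gamma+1}{\gamma-1}|x_0|>\int_0^{\cT(N_0)}J\,dt\ge\frac{J_0}{2\sqrt{P(0)}} .
\]
This contradicts \eqref{crit}, and Theorem \ref{t1} is proved. \qed

\section{Existence and Uniqueness of the Run--Up}\label{s5}
In this section we prove Theorem \ref{t2}.

\subsection{Construction}
For $t_0<T$, apply Lemma \ref{half} to the bore solution at time $t_0$ on $(-\infty,X(t_0)]$. We obtain a solution to the left of the $C_-$ characteristic $x=\chi(t;t_0)$ issuing from $(t_0,X(t_0))$. By uniqueness, these solutions agree with each other and with the bore solution on common domains. The curve $\chi$ is strictly increasing in $t_0$.

Let $T_1$ be the supremum of the times up to which all of them exist, with $n$ bounded uniformly in $t_0$. Their union defines the extension. For $t<T$, Proposition \ref{max} followed by Lemma \ref{half} gives $T_1\ge t+\cT(n(t))$. Since the collapse is regular, $T_1>T$. For $T\le t<T_1$ the same inequality follows by applying Lemma \ref{half} at time $t$ on each half--line.

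Fix $t_1\in(T,T_1)$. Let $c_b=c(t_0,X(t_0))$, and let $\omega$ bound $|r_x|$ in the part of the flow on or to the right of $\chi(\cdot;t_0)$, for $t\le t_1$. By \eqref{rho} and \eqref{diag}, along $\chi$,
\begin{equation}\label{alongchi}
c=c_b\,e^{O(\omega(t-t_0))},\qquad \frac{d\chi}{dt}=s+\Big(\frac1\theta-1\Big)c,\qquad \frac{ds}{dt}=-b'(\chi).
\end{equation}
As $t_0\uparrow T$ we have $c_b\to0$, and the initial values of $(\chi,s)$ tend to $(0,U)$. Hence $(\chi,s,c)\to(Y,Y',0)$ uniformly on $[T,t_1]$. So the union of the domains at time $t\ge T$ is exactly $x<Y(t)$.

Every point of this union to the right of $\chi(\cdot;t_0)$ lies on a curve $\chi(\cdot;t_0')$ with $t_0<t_0'<T$, as one sees by following its $C_-$ characteristic backward. This gives continuity up to $x=Y(t)$, with $c=0$ and $r=s=Y'$ there. We set $\rho=0$ in $x\ge Y(t)$. Part (i) is proved.

\subsection{The profile at the shoreline}
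Let $\tau=T-t_0$. By \eqref{law}, $\tau\sim c_b^{2\gamma}/\Lambda$, so $\tau=o(c_b)$. On the bore, \eqref{Jdot} gives $r=U+O(T-t)$. Also $m\to\infty$ by \eqref{law}, so $M\to0$. Therefore $V=r-c/\theta+Mc=U-(1+o(1))c/\theta$. Integrating with \eqref{law}, we get
\[
X(t_0)=-U\tau+\Big(\frac{2\gamma}{2\gamma+1}+o(1)\Big)\frac{c_b\tau}{\theta}.
\]
For $t_0\le t\le T$, \eqref{alongchi} gives $d\chi/dt=U-(1+1/\theta)c_b+O(\tau)$. Thus $D(t)=Y(t)-\chi(t;t_0)$ satisfies
\begin{equation}\label{DT}
D(T)\sim\Big(1+\frac{1}{\theta(2\gamma+1)}\Big)c_b\tau\sim\kappa\,c_b^{2\gamma+1}\qquad\text{as }t_0\uparrow T .
\end{equation}
For $t\ge T$ we have $D'=(Y'-r)+\frac{\gamma+1}{\gamma-1}c$ on $\chi$. Since $r=Y'$ at the shoreline, $|Y'-r|\le\omega D$. Hence
\begin{equation}\label{D}
D(t)=e^{O(\omega(t-t_0))}\Big(D(T)+\frac{\gamma+1}{\gamma-1}c_b\,(t-T)\Big).
\end{equation}
Formulas \eqref{alongchi}--\eqref{D} give \eqref{profile} when $t_0\uparrow T$ and $t\downarrow T$. For fixed $t>T$ they give $c\asymp Y(t)-x$.

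If $B=0$, then $\partial_+q=-\mu r_xq$. So $q$ is bounded on bounded sets for $t\le t_1$, and $r_x=O(\rho^\nu)$ there. We may then let $\omega\to0$ as $t_0\uparrow T$, and \eqref{D} gives the stated limit. Part (ii) is proved.

\subsection{Uniqueness among entropy solutions}
We use the relative entropy method of Dafermos \cite{Da} and DiPerna \cite{Di}, with a suitable velocity in the dry region.

Fix $t'\in[T,T_1)$. In $x>Y(t)$ define $u$ by $u_t+uu_x=-b'$ and $u(t',\cdot)=Y'(t')$. This problem has a $C^1$ solution with $|u_x|\le1$ on a time interval whose length depends only on $B$. The curve $Y$ is one of its characteristics, so $u$ is continuous across it. In the fluid, $r_x$ is bounded, $s_x$ is bounded from below, and $s$ is locally bounded. Hence $u$ and $c$ are continuous and belong to $W^{1,1}_{\rm loc}$ up to $t=t'$, and $u_x\ge-C$. With $w=c^2/(\gamma-1)$ we have, almost everywhere,
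\begin{equation}\label{strong}
u_t+uu_x+w_x=-b',\qquad w_t+uw_x+(\gamma-1)wu_x=0 .
\end{equation}
By the chain rule our solution satisfies \eqref{euler}, and \eqref{energy} with equality. It grows at most linearly, so it is an entropy solution.

Let $(\varrho,v)$ be another entropy solution with the same density and momentum at time $t'$. Put
\[
H=\frac{p(\varrho)-p(\rho)}{\gamma-1}-w(\varrho-\rho),\qquad E=\tfrac12\varrho(v-u)^2+H,\qquad F=vE+(v-u)\big(p(\varrho)-p(\rho)\big).
\]
Here $H\ge0$, with equality only if $\varrho=\rho$. To the inequality \eqref{energy} for $(\varrho,v)$, add its mass equation multiplied by $u^2/2-w$ and its momentum equation multiplied by $-u$. This is legitimate, since continuous $W^{1,1}$ functions of compact support are admissible test functions by mollification. Using \eqref{strong}, we obtain
\[
E_t+F_x\le-u_x\big(\varrho(v-u)^2+(\gamma-1)H\big)\le CE,\qquad E|_{t=t'}=0 .
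\]
If $\varrho\ge\rho/2$, then $|p(\varrho)-p(\rho)|\le C\varrho^\theta(\varrho H)^{1/2}$. If $\varrho<\rho/2$, then $|p(\varrho)-p(\rho)|\le CH$. In both cases $|F|\le C(1+|x|)E$. Test the inequality with $(1+x^2)^{-\ell}$, where $\ell$ is so large that the integrals converge. Gronwall's inequality gives $E=0$.

We start with $t'=T$ and repeat the argument on consecutive intervals. At each step the two solutions have the same initial values, because they coincide before $t'$ and ours is continuous in time. This proves (iii). \qed

\section{Uniform Bores on a Plane Beach}\label{s6}
In this section we prove Theorem \ref{t3}, so $\gamma=2$ and $b'=1$. We work on the maximal interval $[0,T)$. In Problem (II), this is the maximal interval of a $C^1$ solution with $\lambda_-<0<\lambda_+$ on $x=x_0$, given by Lemma \ref{local}. Put
\[
\phi=u-u_1\ \text{ in (I)},\qquad \phi=u\ \text{ in (II)},\qquad \alpha=-c\,r_x,\qquad W=c^{3/2}\phi .
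\]
In Problem (I) the solution to the left of $\Gamma$ is $u=u_1$, $\rho=\rho_0(x-u_1t)$. There $W=0$ and $\alpha=1$.

\subsection{Identities behind the bore}
The foot of a backward $C_+$ characteristic lies on $t=0$ in (I) and on $x=x_0$ in (II). In the latter case $r_t=0$ at the foot, so $\lambda_+r_x=-1$. In both cases $\alpha>0$ and $1/\alpha-1=\phi/c$ at the foot. By \eqref{ric} and \eqref{reflect}, $\alpha>0$ and $s_x>0$ everywhere. So $c$ decreases along $C_+$, and
\begin{equation}\label{minus}
\partial_-c=\frac\alpha2,\qquad \partial_-\phi=\alpha-1 .
\end{equation}
By \eqref{lax}, $\partial_+(c^{3/2}/\alpha)=-\frac34c^{1/2}$. Since $\partial_+(\phi+2c)=-1$, it follows that
\[
\partial_+\big[c^{3/2}(1/\alpha-1)\big]=\tfrac34c^{1/2}\partial_+\phi .
\]
Integrate by parts along the backward $C_+$ characteristic, and mark values at its foot by $f$. This gives
\begin{equation}\label{alpha}
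c^{3/2}\Big(\frac1\alpha-1\Big)=\frac34c^{1/2}\phi+\frac38I,\qquad I=\int_{C_+}\frac{W}{c^2}\,|dc|+\frac{2W_f}{3c_f}.
\end{equation}
Thus $I$ is the integral of $W$ against a positive measure on the backward $C_+$ characteristic, of total mass at most $1/c$. By \eqref{minus} and \eqref{alpha},
\begin{equation}\label{W}
\frac{dW}{dc}=-\frac34I\qquad\text{along }C_- .
\end{equation}

\subsection{Monotonicity along the bore}
Let $k=\sqrt{(m+1)/2}$. By \eqref{mach} and \eqref{Jdot},
\[
\bar M=k\sqrt m,\qquad M=\frac km,\qquad \frac uc=\frac{(m-1)k}{m},\qquad \dot{\bar c}=-\frac{\bar M}2,\qquad \dot r=-1+(1-M)\alpha .
\]
Since $\dot r>-1$ and $M+1/M<\bar M+1/\bar M<\bar M^2+1$, \eqref{udot} gives $\dot u>0$. Hence $\phi/u$ is nonnegative and nondecreasing on the bore.

We have $r=\bar c\,\big((m-1)k/\sqrt m+2\sqrt m\big)$, whose derivative in $m$ is $\bar c\,(m+k)^2/(2m\bar M)$. Differentiating along the bore, we find
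\begin{equation}\label{mdot}
\dot m=\frac{2m(m-1)\bar M}{\bar c\,(m+k)^2}\,\Phi>0,\qquad
\Phi=\frac{k^2}2+k+\frac1{2(k+1)}+\frac{2k+1}{2m(k+1)}\,\alpha .
\end{equation}

\begin{lemma}\label{Gmono}
Let $G=mc^{3/2}u$ on the bore. Then $\dot G>0$ at every time at which
\begin{equation}\label{alow}
1-\alpha\le\tfrac98(m-1)k .
\end{equation}
\end{lemma}

\begin{proof}
We have $G=\bar c^{\,5/2}m^{5/4}(m-1)k$, and
\[
\frac{d}{dm}\log\big(m^{5/4}(m-1)k\big)=\frac5{4m}+\frac1{m-1}+\frac1{2(m+1)}\ge\frac{5m-3}{2m(m-1)} .
\]
By \eqref{mdot}, it is enough to show that $L\Phi>(m+k)^2$, where $L=\frac45(5m-3)=8k^2-\frac{32}5$. Put $\delta=k-1>0$. The first two functions below are convex for $k\ge1$, so they lie above their tangents at $k=1$:
\begin{align*}
L\Big(\frac{k^2}2+k\Big)-(m+k)^2&=4k^3-\frac{k^2}5-\frac{22k}5-1\ge-\frac85+\frac{36}5\delta,\\
\frac{L}{2(k+1)}&=4\delta+\frac{4}{5(k+1)}\ge\frac25+\frac{19}5\delta,\\
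L\,\frac{2k+1}{2m(k+1)}\,\alpha&\ge\frac{3L}{4m}\,\alpha\ge\frac65\alpha .
\end{align*}
Adding, we get $L\Phi-(m+k)^2\ge11\delta-\frac65(1-\alpha)$. This is positive if $1-\alpha\le9\delta$. For $\delta\ge1/9$ the latter is clear. For $\delta<1/9$, \eqref{alow} gives $1-\alpha\le\frac94k(k+1)\delta\le9\delta$.
\end{proof}

\subsection{A positivity argument}
\begin{proposition}\label{pos}
For all $t<T$ we have $W\ge0$ and $\alpha\le1$ behind the bore, and \eqref{alow} holds on it.
\end{proposition}

\begin{proof}
At $t=0$ these statements follow from $1/\alpha-1=\phi/c$. By Lemma \ref{Gmono} and continuity, it suffices to prove them on an interval $[0,t_1]$, $t_1<T$, on which $\alpha\le5/4$ and $\dot G\ge0$. On such an interval, $mW=G\phi/u$ is nonnegative and nondecreasing along the bore. Let $\Sigma<\infty$ be the supremum of $\max\{-W,0\}$ for $t\le t_1$.

Consider the $C_-$ characteristic emitted by the bore at a time $t_0\le t_1$, and mark values at its starting point by $b$. Since $\bar M$ increases, $\dot{\bar c}=-\bar M/2$ and $\bar c>0$, we have $t_1-t_0\le2\bar c_b/\bar M_b$. By \eqref{minus}, along this characteristic,
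\begin{equation}\label{log}
0\le\frac34\log\frac{c}{c_b}\le\frac34\cdot\frac{5\,\bar c_b}{4\,c_b\bar M_b}\le\frac{15}{16\,m_b}.
\end{equation}
Since $I\ge-\Sigma/c$, \eqref{W} and \eqref{log} give $W\le W_b+\Sigma$ on it. The same holds for every earlier emission time. By the monotonicity of $mW$, we obtain $W\le m_bW_b+\Sigma$ on all characteristics emitted at or before $t_0$. In Problem (I) this also holds to the left of $\Gamma$.

Consequently $I\le(m_bW_b+\Sigma)/c$ on the characteristic emitted at $t_0$. Using \eqref{W} and \eqref{log} again, we find
\[
W\ge W_b-\frac{15}{16\,m_b}(m_bW_b+\Sigma)\ge-\frac{15}{16}\Sigma .
\]
As $t_0$ is arbitrary, $\Sigma=0$. So $W\ge0$ and $I\ge0$, and \eqref{alpha} gives $\alpha\le1$. On the bore we now have $I\le mW/c$, and hence
\[
1-\alpha\le\frac1\alpha-1\le\Big(\frac34+\frac38m\Big)\frac\phi c\le\frac98\,\frac{mu}{c}=\frac98(m-1)k .\qedhere
\]
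\end{proof}

\subsection{Proof of Theorem \ref{t3}}
By \eqref{alpha} and Proposition \ref{pos},
\[
\frac1{|r_x|}=\frac c\alpha\ge c+\frac34\phi\ge\frac12(2c+\phi).
\]
The function $2c+\phi$ differs from $r$ by a constant, so it decreases in $x$. On the bore it is continuous, positive, and larger than the strictly increasing function $\phi\ge0$. Hence it has a positive lower bound. As $s_x>0$, the function $n$ is bounded, say by $K$. For Problem (I), Theorems \ref{t1} and \ref{t2} now apply.

In Problem (II) we must also control the boundary $x=x_0$. There $\lambda_+\ge r/2$, which is a positive constant, because $u\ge0$. Next, $\partial_-\lambda_-=-1+\alpha/2\le-1/2$. So a $C_-$ characteristic emitted at time $t_0$ can reach the boundary only with $\lambda_-\le-\sqrt{X(t_0)-x_0}$. The emission time increases with the arrival time. Thus $\lambda_-<0<\lambda_+$ holds uniformly on the boundary, and the argument of Section \ref{alt} gives $X(T-)=0$.

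Take $t_2<T$ close to $T$, with $T-t_2<\cT(K)$. Extend the solution at time $t_2$ to $x<x_0$ so that \eqref{data} holds and $n(t_2)\le K$. The resulting bore solution agrees with ours to the right of the $C_+$ characteristic from $(t_2,x_0)$. That curve has bounded speed, so it stays away from the bore. By Proposition \ref{max} the new solution has a regular collapse at time $T$. Theorems \ref{t1} and \ref{t2} therefore describe the flow near $(T,0)$.

It remains to prove \eqref{weak}. While $m\le2$, Proposition \ref{pos} gives $\Phi=\frac52+O(m-1)$, and $\Phi\ge\frac32$. By \eqref{mdot},
\[
-\frac{d\log\bar c}{dm}=\frac{(m+k)^2}{4m(m-1)\Phi}=\frac{2}{5(m-1)}+O(1).
\]
Since $m\to\infty$, there is a time at which $m=2$, and then $\bar c\asymp\sqrt d\,(m_0-1)^{2/5}$. At that time $J$ and $r$ are fixed positive multiples of $\bar c$. By \eqref{Jdot} and $0<\alpha\le1$, $J$ increases to $U$ and $r$ decreases to $U$. This gives \eqref{weak}. \qed

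\section{Onset of the Backwash Bore}\label{s7}
In this section we prove Theorem \ref{t4}. For Cauchy problems away from the vacuum, blowup from compressive data is due to Lax \cite{Lax} and, for large data, to Chen, Pan and Zhu \cite{CPZ}. Here we must also separate the singularity from the shoreline.

By \eqref{ric} and \eqref{reflect}, $r_x<0\le s_x$ for all $t<T_1$. So $\rho$ is nonincreasing along $C_+$ and increasing along $C_-$. On the $C_+$ characteristic from $\xi$ we have $r+t=r_0(\xi)$. On the shoreline we have $r+t=U+T=r_0(\xi_*)$, with $\xi_*$ as in Section \ref{s4}. Since $r_0$ is strictly decreasing, the characteristics with $\xi<\xi_*$ meet neither the bore nor the shoreline. For $t\ge T$ they fill the fluid. Along them, \eqref{lax} gives
\begin{equation}\label{Theta}
r_x=\frac{r_0'(\xi)}{\Theta}\Big(\frac{\rho}{\rho_0(\xi)}\Big)^\nu,\qquad
\Theta(t,\xi)=1+\mu r_0'(\xi)\int_0^t\Big(\frac{\rho}{\rho_0(\xi)}\Big)^\nu dt'>0\qquad(t<T_1).
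\end{equation}
In particular $|r_x|\le N_0/\Theta$.

\smallskip
\noindent\textbf{Step 1. The lifespan is finite.}
If $T_1=\infty$, then \eqref{Theta} forces $\rho\to0$ along each of these characteristics. Their speeds are $r_0(\xi)-t-(1/\theta-1)c$. For $\xi<\xi'<\xi_*$, the derivative of $x(t,\xi')-x(t,\xi)$ thus tends to $r_0(\xi')-r_0(\xi)<0$. The two curves would cross, which is impossible. Hence $T_1<\infty$. By Theorem \ref{t2}(i), $n(t)\ge1/(T_1-t)$.

\smallskip
\noindent\textbf{Step 2. Location of the singularity.}
The function $\Theta$ is decreasing and uniformly Lipschitz in $t$, so it extends continuously to $t=T_1$. Since $n\to\infty$, we have $\inf_{\xi<\xi_*}\Theta(T_1,\xi)=0$. By \eqref{data}, $\Theta(T_1,\xi)\to1$ as $\xi\to-\infty$.

Since $\Theta_t=\mu r_x\Theta$ and the collapse is regular, $\Theta(T,\cdot)$ has a positive lower bound. As $\xi\uparrow\xi_*$, the value $r(T,x(T,\xi))$ tends to $U$, and so $x(T,\xi)\to0$. Therefore
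\[
0\le\Theta(T,\xi)-\Theta(T_1,\xi)\le C\rho\big(T,x(T,\xi)\big)^\nu\to0 .
\]
It follows that there are $\hat\xi<\xi'<\xi_*$ and $\varepsilon>0$ such that $\Theta(T_1,\hat\xi)=0$, while $\Theta\ge\varepsilon$ for $\xi'\le\xi<\xi_*$.

\smallskip
\noindent\textbf{Step 3. The density stays positive.}
In the strip $x(t,\xi')\le x<Y(t)$, $T\le t<T_1$, we have $|r_x|\le N_0/\varepsilon$. Across it, $r$ drops by the fixed amount $r_0(\xi')-r_0(\xi_*)$. So its width has a positive lower bound. Estimate \eqref{D} holds with a fixed $\omega$ as long as $\chi(\cdot;t_0)$ remains in the strip. Hence, for some $t_0$ close to $T$, this curve remains in the strip until $T_1$.

The backward $C_-$ characteristics from the curve $x(\cdot,\hat\xi)$ therefore end on a compact set, namely the segment $\{0\}\times[\hat\xi,x_0]$ together with the bore for $0\le t\le t_0$. On this set $\rho$ has a positive lower bound and $\rho^{-\nu}s_x$ is bounded. Along $C_-$ the first quantity increases, and the second is nonincreasing. Thus on $x(\cdot,\hat\xi)$ the density lies between positive constants and $s_x$ is bounded. By \eqref{Theta}, $r_x\to-\infty$ there, and so does $\rho_x=\rho\,(r_x-s_x)/(2c)$.

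\smallskip
\noindent\textbf{Step 4. The time of breaking.}
Assume that $N_0\sup r_0<1$. On the bore $0<r\le\sup r_0-t$, so $T\le\sup r_0<1/N_0=\cT(N_0)$. By Proposition \ref{max} and Theorem \ref{t1}, the collapse is regular. By Theorem \ref{t2}(i), $T_1\ge1/N_0>\sup r_0$. The shoreline $Y=U(t-T)-\frac12(t-T)^2$ attains its maximum $U^2/2$ at the time $T+U=r_0(\xi_*)<T_1$. Finally, $u<r\le\sup r_0-t<0$ in the whole fluid for $\sup r_0<t<T_1$. This completes the proof. \qed

\end{document}
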